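\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=magenta,citecolor=cyan]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\mcA}{\mathcal{A}}
\newcommand{\mcC}{\mathcal{C}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\cell}{\mathfrak{c}}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[A short proof of Anderson-Bernoulli localization]{A short proof of localization near the edge for the lattice Anderson-Bernoulli model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Li, Liu, and Zhang recently proved that the Anderson model on $\Z^d$ with Bernoulli potential is localized near the bottom of its spectrum in every dimension. We give a short and elementary proof of their theorem, which also bounds all dynamical moments in expectation. It needs no Sperner theorem, no free sites, and no unique continuation beyond the cone property. The new ingredient is a counting argument that exposes the potential around a resonance shell by shell. In each shell the earlier shells determine a small box, and one flip in that box destroys the resonance.
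\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result and background}
The Anderson model \cite{And58} describes a quantum particle in a crystal with random impurities. For an alloy of two kinds of atoms one obtains the \emph{Anderson-Bernoulli model (ABM)}
\begin{equation}\label{eq:H}
 H=-\Delta+\lambda V,\qquad (Hf)(x)=(2d+\lambda V_x)f(x)-\sum_{y\sim x}f(y),
\end{equation}
acting on $\ell^2(\Z^d)$. Here $\lambda>0$, the sum runs over the $2d$ nearest neighbors of $x$, and the $V_x$ are independent with $\P[V_x=0]=\P[V_x=1]=1/2$. Write $P_H(I)$ for the spectral projection of $H$ on $I$, $\delta_x$ for the indicator of the site $x$, and $\langle X\rangle$ for multiplication by $(1+\|x\|_2^2)^{1/2}$.

\begin{theorem}\label{thm:main}
Let $d\ge1$ and $\lambda>0$. There is $E_*=E_*(d,\lambda)\in(0,1)$ such that, with probability one, the spectrum of $H$ in $[0,E_*]$ is pure point and all the corresponding eigenfunctions decay exponentially. In addition, for all $b>0$ and all $s>0$,
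\begin{equation}\label{eq:SDL}
 \E\Bigl[\sup_{t\in\R}\bigl\|\langle X\rangle^{bd}\exp(-itH)P_H([0,E_*])\delta_0\bigr\|_{\ell^2(\Z^d)}^s\Bigr]<\infty .
\end{equation}
\end{theorem}

This contains the theorem of Li, Liu, and Zhang \cite[Theorem 1.1]{LLZ26}, where \eqref{eq:SDL} is obtained for $s<p_0/(b+1/2)$ with some $p_0=p_0(d)>0$. The restriction on $s$ disappears because our probability bounds are stretched exponential in the scale; see \eqref{eq:correlator}. The only result on Schr\"odinger operators that we use without proof is the classical existence of polynomially bounded generalized eigenfunctions, stated in Section~\ref{ssec:loc}.

We briefly recall how the problem developed.

\smallskip
\noindent\textbf{Regular potentials and one dimension.}
When the single-site law is sufficiently regular, localization near the spectral edge follows from the \emph{multiscale analysis (MSA)} of Fr\"ohlich and Spencer \cite{FS83,FMSS85,DK89}, or from fractional moments \cite{AM93}. In the MSA, regularity supplies the \emph{Wegner estimate}, which says that a finite box is unlikely to have an eigenvalue very close to a given energy. For Bernoulli potentials on $\Z$, Carmona, Klein, and Martinelli \cite{CKM87} obtained such an estimate from transfer matrices.

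\smallskip
\noindent\textbf{The ABM through unique continuation.}
Bourgain \cite{Bou04} and Bourgain and Kenig \cite{BK05} proved Wegner estimates inside the induction on scales. They keep a supply of unexposed \emph{free sites}, show that many of them influence a resonant eigenvalue, and apply Sperner's theorem. On $\R^d$ the influence is bounded below by quantitative unique continuation. Lattice substitutes were found by Ding and Smart \cite{DS20} for $d=2$, by Li and Zhang \cite{LZ22} for $d=3$, and in \cite{LLZ26} for all $d$. This route gives failure probabilities that are only a small negative power of the scale, and a further substantial argument is then needed to reach localization \cite{BK05,GK13,RZ25}. More recently, Ganguly and Nachmias \cite{GN26} showed by elementary means that eigenfunctions in a box have almost full support. As they point out, this does not give the quantitative control needed for localization.

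\smallskip
\noindent\textbf{Arguments with one site per annulus.}
Two works are closest to ours in method. Imbrie \cite{Imb21} combines Schur complements with one influential site in each annulus around a resonance. He proves localization at large disorder for potentials taking sufficiently many values. Liu, Shi, and Zhang \cite{LSZ26} develop this idea into a martingale argument for a hierarchical ABM with high and wide deterministic barriers. Both use only the \emph{cone property}, by which a solution decays at most exponentially along some path. We show that this property is enough for \eqref{eq:H} itself.

\subsection{Proof strategy}
Fix an energy, and consider the step from a scale $\ell$ to a scale $L$ that is a large power of $\ell$. A box $\Lambda$ of size $L$ typically has a small set $B$ of bad sites, such that the Green's function of $\Lambda\setminus B$ decays. We put the sites of $B$ back one at a time. Each of them adds a term $u(x)u(y)/q$ to the Green's function, where $u$ solves the equation with boundary value $1$ at the new site and $q$ is a scalar Schur complement. We must show that $q$ is rarely very small.

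\smallskip
\noindent\textbf{Restoring one site.}
Expose the potential in successive shells around $B$. Flipping $V_z$ changes $q$ by roughly $u(z)^2$, and $u$ drops by a large factor across each shell. So a flip at a site where $|u|$ is nearly maximal in the current shell cannot be compensated by later shells. The difficulty is that this site depends on the unexposed potential. However, decay of the Green's function lets us locate such a site, from the earlier shells alone, inside a box $Y$ of size about $\ell^2$. Each shell then removes a fraction $1/(|Y|+1)$ of the configurations that could still be resonant. This gain is small, but we use many more than $|Y|$ shells. The argument compares only configurations that already have good Green's functions, so nothing is conditioned on and no site is frozen.

\smallskip
\noindent\textbf{Restoring all the sites.}
We require $|q|$ to be large compared with $u^2$ \emph{outside the exposed shells}. Then $u(x)u(y)/q$ is negligible in the unexposed region, which is the only place where the one-site argument uses the Green's function. Hence the argument can be repeated for the next site of $B$ with fresh shells. The cone property bounds each $|q|$ from below, and Cramer's rule gives decay of the Green's function of $\Lambda$.

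\subsection{Discussion on the origin of the ideas}
The use of one site per annulus comes from \cite{Imb21,LSZ26}, and the destruction of a resonance by a single flip also appears in \cite{DS20,GN26}. For the cone property see \cite{CS83,Imb21,LZ22,LSZ26}. Deleting bad sites and estimating the determinant of a Schur complement is familiar from quasi-periodic operators \cite{BGS02}. Section~\ref{sec:msa} adapts standard arguments. The induction follows \cite{FS83,DK89}, the passage from one energy to all energies draws on \cite{MS85,BK05,ETV11,Chu12}, and the dynamical bound follows \cite{DS01,GK01}. What is new, to our knowledge, is the prediction of the influential site up to a small box in Lemma~\ref{lem:one-site}, and the iteration of that lemma in Theorem~\ref{thm:wegner}.

\smallskip
\noindent\textbf{Notation.}
For $x\in\Z^d$, $|x|$ is the $\ell^\infty$ norm, and distances are taken in this norm. Put $Q_r(a)=\{x\in\Z^d:|x-a|\le r\}$, $Q_r=Q_r(0)$, and
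\[
 K=4d+\lambda,\qquad \alpha=40d .
\]
Note that $0\le H\le K$. For a finite $D\subset\Z^d$, let $H_D$ be the restriction of the matrix $H$ to $D\times D$, and let $G_D=(H_D-E)^{-1}$ when the inverse exists. Functions and kernels on $D$ are extended by zero. Applying $G_D$ to $(H_D-E)(f|_D)$ gives, for every $f:\Z^d\to\C$ and $x\in D$,
\begin{equation}\label{eq:poisson}
 f(x)=\sum_{y\in D}G_D(x,y)\,((H-E)f)(y)+\sum_{y\in D,\ z\notin D,\ y\sim z}G_D(x,y)f(z).
\end{equation}

\smallskip
\noindent\textbf{Organization.}
Section~\ref{sec:one-site} proves the one-site lemma, and Section~\ref{sec:wegner} derives the Wegner estimate from it. Section~\ref{sec:msa} carries out the MSA and proves Theorem~\ref{thm:main}.

\section{The one-site lemma}\label{sec:one-site}

Fix $E\in\R$, a finite set $\Lambda\subset\Z^d$, and a nonempty $B\subset\Lambda$. For integers $r\ge0$ define
\begin{equation}\label{eq:exterior}
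 O_r=\{x\in\Lambda:\dist(x,B)>r\},\qquad \|f\|_r=\max_{x\in O_r}|f(x)|,
\end{equation}
with $\|f\|_r=0$ if $O_r$ is empty.

Take $\xi\in B$ and a set $D$ with $\Lambda\setminus B\subset D\subset\Lambda\setminus\{\xi\}$. When $G_D$ exists, put
\begin{equation}\label{eq:uq}
 u(x)=\delta_\xi(x)+\sum_{y\sim\xi}G_D(x,y),\qquad q=((H-E)u)(\xi).
\end{equation}
Then $u$ is real and supported in $D\cup\{\xi\}$, $u(\xi)=1$, and $(H-E)u=0$ on $D$. The number $q$ is the Schur complement of $H_D-E$ in $H_{D\cup\{\xi\}}-E$. Therefore
\begin{equation}\label{eq:schur}
 \det(H_{D\cup\{\xi\}}-E)=q\det(H_D-E),\qquad
 G_{D\cup\{\xi\}}(x,y)=G_D(x,y)+\frac{u(x)u(y)}{q}\quad\text{if }q\ne0 .
\end{equation}

\begin{lemma}\label{lem:one-site}
Let $r\ge0$ and $w,T\ge1$ be integers, and let $A\ge\max\{10,|\Lambda|,1/\lambda\}$. Let $\mcA\subset\{0,1\}^\Lambda$ be the set of potentials for which $G_D$ exists,
\begin{equation}\label{eq:local}
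 1+K\sum_{y\in O_r}|G_D(x,y)|\le A,\qquad
 K\sum_{y\in O_r,\ |y-x|\ge w}|G_D(x,y)|\le A^{-10}\qquad\text{for all }x\in O_r,
\end{equation}
and
\begin{equation}\label{eq:resonant}
 |q|<A^{11}\|u\|_{r+2wT}^2 .
\end{equation}
Then $\P[\mcA]\le\exp(-T/(2w)^d)$.
\end{lemma}

\begin{proof}
Put $\rho_i=r+2wi$. In Steps 1--4 we fix $0\le i<T$ and write $\rho=\rho_i$ and $\rho^+=\rho_{i+1}$. Objects associated with potentials $V'$ and $V^\circ$ carry the same superscript.

\smallskip
\noindent\textbf{Step 1: decay across a shell.}
We claim that for every $V\in\mcA$,
\begin{equation}\label{eq:decay}
 \|u\|_{\rho^+}\le A^{-10}\|u\|_\rho .
\end{equation}
Let $v$ equal $u$ on $O_{\rho+1}$ and zero elsewhere, and let $f=(H_D-E)v$. Since $(H-E)u=0$ on $D$, the function $f$ is supported on sites at distance $\rho+1$ or $\rho+2$ from $B$, and $|f|\le2d\|u\|_\rho$. A point $x\in O_{\rho^+}$ is at distance at least $2w-1\ge w$ from those sites, and $u(x)=v(x)=(G_Df)(x)$. The second bound in \eqref{eq:local} now gives \eqref{eq:decay}.

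\smallskip
\noindent\textbf{Step 2: compare two potentials.}
Let $V,V'\in\mcA$ agree outside $O_\rho$. The function $u-u'$ is supported in $D$, and $(H-E)(u-u')=\lambda(V'-V)u'$ on $D$. Also $q=\langle u',(H-E)u\rangle$ and $q'=\langle u,(H'-E)u'\rangle$. Hence
\begin{align}
 u(x)&=u'(x)+\lambda\sum_{y\in O_\rho}G_D(x,y)(V'_y-V_y)u'(y),\label{eq:u-diff}\\
 q-q'&=\lambda\sum_{y\in O_\rho}(V_y-V'_y)u(y)u'(y).\label{eq:q-diff}
\end{align}
From \eqref{eq:u-diff} and \eqref{eq:local} we obtain
\begin{gather}
 \|u\|_\rho\le A\|u'\|_\rho,\label{eq:compare-1}\\
 |u(x)|\le A\max_{y\in O_\rho,\ |y-x|<w}|u'(y)|+A^{-10}\|u'\|_\rho,\qquad x\in O_\rho.\label{eq:compare-2}
\end{gather}
Both potentials lie in $\mcA$, so their roles can be exchanged.

\smallskip
\noindent\textbf{Step 3: locate an influential site.}
Fix $V^\circ\in\mcA$. By \eqref{eq:resonant}, $O_\rho$ is nonempty. Choose $x^\circ\in O_\rho$ with $|u^\circ(x^\circ)|=\|u^\circ\|_\rho$, and set
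\[
 Y=\{y\in O_\rho:|y-x^\circ|<w\},\qquad\text{so that}\quad |Y|+1\le(2w)^d .
\]
Let $V\in\mcA$ be any potential that agrees with $V^\circ$ outside $O_\rho$. Put $a=\|u\|_\rho$, which is positive by \eqref{eq:resonant}. Apply \eqref{eq:compare-1} to the pair $(V,V^\circ)$ and \eqref{eq:compare-2} to the pair $(V^\circ,V)$:
\[
 a/A\le|u^\circ(x^\circ)|\le A\max_Y|u|+A^{-10}a .
\]
Thus there is a site $z=z(V)\in Y$ with
\begin{equation}\label{eq:z}
 |u(z)|\ge\frac{a}{2A^2}.
\end{equation}
By \eqref{eq:decay}, $z\notin O_{\rho^+}$.

\smallskip
\noindent\textbf{Step 4: a flip at $z$ cannot be compensated.}
With $V$ and $z$ as in Step 3, we claim that no $V'\in\mcA$ differs from $V$ at $z$ and agrees with $V$ outside $O_{\rho^+}\cup\{z\}$.

Suppose that such a $V'$ exists. By \eqref{eq:compare-1}, $\|u'\|_\rho\le Aa$. Then \eqref{eq:decay} gives
\begin{equation}\label{eq:tails}
 \|u\|_{\rho^+}\le A^{-9}a,\qquad \|u'\|_{\rho^+}\le A^{-9}a .
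\end{equation}
Taking $x=z$ in \eqref{eq:u-diff} shows that $|u(z)|\le A\max\{|u'(z)|,\|u'\|_{\rho^+}\}$. In view of \eqref{eq:z} and \eqref{eq:tails}, this forces $|u'(z)|\ge a/(2A^3)$. So the term $y=z$ dominates \eqref{eq:q-diff}:
\[
 |q-q'|\ge\lambda a^2\Bigl(\frac1{4A^5}-|\Lambda|A^{-18}\Bigr)\ge\frac{\lambda a^2}{5A^5}.
\]
On the other hand, \eqref{eq:resonant} and \eqref{eq:tails} give $|q|+|q'|<2A^{-7}a^2$. These two bounds are incompatible, because $\lambda A^2\ge10$.

\smallskip
\noindent\textbf{Step 5: count.}
For $0\le i\le T$, let $\mcA_i$ be the set of $W\in\{0,1\}^\Lambda$ that agree outside $O_{\rho_i}$ with some element of $\mcA$. Then $\mcA\subset\mcA_T\subset\dots\subset\mcA_0$. For $i<T$, the set $\mcA_i$ is a disjoint union of subcubes
\[
 \mcC=\{W:W=V^\circ\text{ outside }O_{\rho_i}\},\qquad V^\circ\in\mcA .
\]
Fix one subcube and one representative $V^\circ$, and take $Y$ from Step 3.

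Given $W\in\mcC\cap\mcA_{i+1}$, choose $V\in\mcA$ that agrees with $W$ outside $O_{\rho_{i+1}}$. Then $V\in\mcC$. By Step 4, flipping $W$ at $z(V)\in Y$ produces an element of $\mcC\setminus\mcA_{i+1}$. Each such element arises from at most $|Y|$ choices of $W$, so
\[
 |\mcC\cap\mcA_{i+1}|\le|Y|\,|\mcC\setminus\mcA_{i+1}|,\qquad\text{that is,}\qquad
 |\mcC\cap\mcA_{i+1}|\le\Bigl(1-\frac1{|Y|+1}\Bigr)|\mcC| .
\]
Summing over the subcubes gives $\P[\mcA_{i+1}]\le(1-(2w)^{-d})\P[\mcA_i]$. Iterating over $0\le i<T$ proves the lemma.
\end{proof}

\section{Wegner estimate}\label{sec:wegner}

\subsection{Regular sets and the statement}

\begin{definition}
A finite set $D\subset\Z^d$ is \emph{$(t,m)$-regular} at the energy $E$ if $G_D$ exists and
\[
 |G_D(x,y)|\le\exp(t-m|x-y|)\qquad\text{for all }x,y .
\]
The empty set counts as regular. An \emph{$\ell$-cell} is a cube $\cell=a+\{0,\dots,\ell-1\}^d$ with $a\in\ell\Z^d$. We write $\cell^+$ for the concentric cube of side $3\ell$, which is a union of $3^d$ cells.
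\end{definition}

\begin{theorem}\label{thm:wegner}
Let $\ell$ be an integer, large enough in terms of $d$ and $\lambda$. Let $L=\ell^\alpha$, $E\in[0,1]$, and $\ell^{-1/2}\le m\le1$. Fix a union $\Lambda$ of at most $3^d$ $L$-cells, and a set $B\subset\Lambda$ with $|B|\le\ell^{d+2}$. Then
\[
 \P\bigl[\Lambda\setminus B\text{ is }(\ell,m)\text{-regular, but }\Lambda\text{ is not }(\sqrt L,m)\text{-regular}\bigr]\le\exp(-\ell^3).
\]
\end{theorem}

The proof uses two deterministic lemmas. We keep the notation \eqref{eq:exterior}.

\subsection{The cone property}
The first lemma orders $B$ so that the usual cone argument never needs the equation at a site that is still deleted.

\begin{lemma}\label{lem:cone}
Let $\Lambda$ be a finite union of $L$-cells, let $B\subset\Lambda$ have $k\ge1$ elements, and let $R\ge0$ be an integer with $k(2R+3)<L$. There is an enumeration $\xi_1,\dots,\xi_k$ of $B$ with the following property, for every potential, every $E\in[0,1]$, and every $j$. If $u$ is supported in $\Lambda$, $u(\xi_j)=1$, and $(H-E)u=0$ on $\Lambda\setminus\{\xi_j,\dots,\xi_k\}$, then
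\[
 \|u\|_R\ge K^{-k(2R+1)} .
\]
\end{lemma}

\begin{proof}
Write $\pi(x)$ for the first coordinate of $x$. Since $k(2R+3)<L$, each interval $[aL,(a+1)L)$ with $a\in\Z$ contains an integer $t_a$ at distance at least $R+2$ from $\pi(B)$. When $\pi(x)$ lies in this interval, put $h(x)=|\pi(x)-t_a|$. Enumerate $B$ so that $h(\xi_1)\le\dots\le h(\xi_k)$.

Suppose that $x\in\Lambda\setminus O_R$ and $h(x)\le h(\xi_j)$. Then $h(x)\ge2$ by the choice of $t_a$. Let $x'$ be the neighbor of $x$ one step closer to the hyperplane $\pi=t_a$. It lies in the same cell as $x$, and $h(x')<h(\xi_j)$. So the equation holds at $x'$, and it reads
\[
 u(x)=(2d+\lambda V_{x'}-E)u(x')-\sum_{y\sim x',\ y\ne x}u(y).
\]
One of the sites on the right, say $x''$, satisfies $|u(x'')|\ge|u(x)|/K$. Its first coordinate is one or two steps closer to $t_a$ than that of $x$. If $u(x)\ne0$, then $x''\in\Lambda$.

Start at $\xi_j$ and repeat the move $x\mapsto x''$ until $O_R$ is reached. The first coordinates along this path are distinct, and $\pi$ takes at most $k(2R+1)$ values on $\Lambda\setminus O_R$. Hence at most $k(2R+1)$ moves are made.
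\end{proof}

\subsection{From a determinant to off-diagonal decay}
The second lemma shows that restoring $B$ does not reduce the rate of decay.

\begin{lemma}\label{lem:cramer}
Let $E,m\in[0,1]$ and $t\ge0$. Let $\Lambda$ be finite, and let $B\subset\Lambda$ have $k\ge1$ elements. Suppose that $\Lambda\setminus B$ is $(t,m)$-regular and that $\Theta=\det(H_\Lambda-E)/\det(H_{\Lambda\setminus B}-E)$ is nonzero. Then
\[
 |G_\Lambda(x,y)|\le|\Theta|^{-1}(k+1)!\,(3K^2e^t)^{k+1}\exp(-m|x-y|),\qquad x,y\in\Lambda .
\]
\end{lemma}

\begin{proof}
Write $G=G_{\Lambda\setminus B}$. For $x\in\Lambda$ and $\xi,\xi'\in B$, set
\[
 U(x,\xi)=\delta_\xi(x)+\sum_{z\sim\xi}G(x,z),\qquad
 M(\xi,\xi')=(H-E)(\xi,\xi')-\sum_{z\sim\xi,\ z'\sim\xi'}G(z,z').
\]
The matrix $M$ is the Schur complement on $B$. Thus $\det M=\Theta$ and $G_\Lambda=G+UM^{-1}U^{\mathsf T}$, which gives
\[
 \Theta\,G_\Lambda(x,y)=\det\begin{pmatrix}G(x,y)&U(x,\cdot)\\-U(y,\cdot)^{\mathsf T}&M\end{pmatrix}.
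\]
Label the rows by $x$ and the points of $B$, and the columns by $y$ and the points of $B$. By regularity, an entry with labels $p,p'$ has modulus at most $3K^2\exp(t-m|p-p'|)$. In each of the $(k+1)!$ terms of the determinant, the vectors $p-p'$ add up to $x-y$. Their lengths therefore add up to at least $|x-y|$.
\end{proof}

\subsection{Proof of the Wegner estimate}

\begin{proof}[Proof of Theorem~\ref{thm:wegner}]
We may assume that $k=|B|\ge1$. Take
\[
 A=\exp(2\ell),\qquad w=\ell^2,\qquad T=\ell^{2d+4},\qquad r_j=2wTj,\qquad R=r_k\le2\ell^{3d+8}.
\]
For large $\ell$ we have $k(2R+3)<L$ and $A\ge\max\{10,|\Lambda|,1/\lambda\}$. Enumerate $B$ by Lemma~\ref{lem:cone}, and put $D_j=(\Lambda\setminus B)\cup\{\xi_1,\dots,\xi_j\}$. Let $u_j,q_j$ be given by \eqref{eq:uq} with $D=D_{j-1}$ and $\xi=\xi_j$.

\smallskip
\noindent\textbf{Step 1: the good events.}
Let $\mcE_0$ be the event that $D_0=\Lambda\setminus B$ is $(\ell,m)$-regular. For $1\le j\le k$, define
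\[
 \mcE_j=\mcE_{j-1}\cap\bigl\{|q_j|\ge A^{11}\|u_j\|_{r_j}^2\bigr\}.
\]
On $\mcE_j$, Lemma~\ref{lem:cone} gives
\begin{equation}\label{eq:q-lower}
 |q_j|\ge\|u_j\|_R^2\ge K^{-2k(2R+1)}>0 .
\end{equation}
So $G_{D_j}$ exists on $\mcE_j$ by \eqref{eq:schur}, and the next event is well defined.

\smallskip
\noindent\textbf{Step 2: their probability.}
On $\mcE_j$, summing the rank-one terms in \eqref{eq:schur} yields
\[
 |G_{D_j}(x,y)|\le\exp(\ell-m|x-y|)+kA^{-11},\qquad x,y\in O_{r_j}.
\]
Both $k$ and $|\Lambda|$ are polynomially bounded in $\ell$, and $mw\ge\ell^{3/2}$. For large $\ell$ we therefore have
\[
 1+K|\Lambda|\bigl(e^\ell+kA^{-11}\bigr)\le A,\qquad K|\Lambda|\bigl(e^{\ell-mw}+kA^{-11}\bigr)\le A^{-10}.
\]
Thus \eqref{eq:local} holds on $\mcE_j$ with $D=D_j$ and $r=r_j$. For $j<k$, it follows that $\mcE_j\setminus\mcE_{j+1}$ is contained in the set $\mcA$ of Lemma~\ref{lem:one-site}, taken with this $D$, this $r$, and $\xi=\xi_{j+1}$. Hence
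\[
 \P[\mcE_0\setminus\mcE_k]\le k\exp(-2^{-d}\ell^4)\le\exp(-\ell^3).
\]

\smallskip
\noindent\textbf{Step 3: regularity on $\mcE_k$.}
By \eqref{eq:schur} and \eqref{eq:q-lower}, on $\mcE_k$ the ratio $\Theta$ of Lemma~\ref{lem:cramer} satisfies
\[
 |\Theta|=|q_1\cdots q_k|\ge K^{-2k^2(2R+1)}\ge K^{-10\ell^{5d+12}} .
\]
That lemma shows that $\Lambda$ is $(C\ell^{5d+12},m)$-regular, with $C=C(d,\lambda)$. For large $\ell$ we have $C\ell^{5d+12}\le\ell^{20d}=\sqrt L$, which finishes the proof.
\end{proof}

\section{Multiscale analysis and localization}\label{sec:msa}

\subsection{Multiscale analysis}

\begin{definition}
An $\ell$-cell $\cell$ is \emph{$m$-good} at $E$ if every union of $\ell$-cells contained in $\cell^+$ is $(\sqrt\ell,m)$-regular at $E$. This property depends only on the potential in $\cell^+$.
\end{definition}

\begin{lemma}\label{lem:patch}
Let $\ell$ be large enough in terms of $d$. Let $m\le1$, and assume that $m'=m-2\ell^{-1/2}\ge0$. Then every finite union $D$ of $m$-good $\ell$-cells is $(\ell,m')$-regular.
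\end{lemma}

\begin{proof}
Let $y_0\in D$ and $\theta\in\{0,1\}$. Suppose that $f$ is supported in $D$ and $(H_D-E)f=\theta\delta_{y_0}$. Put $N=\max_x e^{m'|x-y_0|}|f(x)|$. For $x$ in a cell $\cell\subset D$, apply \eqref{eq:poisson} on $D\cap\cell^+$. A boundary pair $y\sim z$ with $f(z)\ne0$ has $z\notin\cell^+$. So $|x-z|\ge\ell$, and
\[
 |G_{D\cap\cell^+}(x,y)|\le\exp(\sqrt\ell+1-m|x-z|)\le\exp(1-\sqrt\ell-m'|x-z|).
\]
There are at most $2d(3\ell)^d$ such pairs, whence
\[
 N\le\theta e^{\sqrt\ell}+2d(3\ell)^de^{1-\sqrt\ell}N\le\theta e^{\sqrt\ell}+N/2 .
\]
The case $\theta=0$ shows that $G_D$ exists. The case $\theta=1$ gives $N\le2e^{\sqrt\ell}\le e^\ell$ for $f=G_D(\cdot,y_0)$.
\end{proof}

\begin{theorem}\label{thm:msa}
There are an integer $n\ge2$ and numbers $E_*,m\in(0,1/2)$, depending only on $d$ and $\lambda$, with the following property. Put $L_0=n$ and $L_{j+1}=L_j^\alpha$. For every $j\ge1$, every $E\in[0,E_*]$, and every $L_j$-cell $\cell$,
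\[
 \P[\cell\text{ is not }m\text{-good at }E]\le\exp(-L_{j-1}).
\]
\end{theorem}

\begin{proof}
Take $n$ large in terms of $d$ and $\lambda$, and set
\[
 E_*=\frac{\min(1,\lambda)}{8n^2},\qquad m_1=\frac{E_*}{K},\qquad m_{j+1}=m_j-2L_j^{-1/2},\qquad m=\frac{m_1}2 .
\]
Since $\sum_{j\ge1}L_j^{-1/2}\le2n^{-20d}$, we have $m_j\ge m\ge L_1^{-1/2}$ for all $j\ge1$. Fix $E\in[0,E_*]$. We prove the bound by induction on $j$, with $m_j$ in place of $m$.

\smallskip
\noindent\textbf{Step 1: the initial scale.}
Let $\cell$ be an $L_1$-cell, and let $e_1$ be the first coordinate vector. Outside an event of probability at most $(3L_1)^d4^{-n}\le e^{-n}$, each segment $\{x+ie_1:0\le i<2n\}$ with $x\in\cell^+$ contains a site where $V=1$. Assume this, and let $f$ be real and supported in a set $D\subset\cell^+$. Telescoping from $x$ to that site and using the Cauchy--Schwarz inequality, we get
\[
 f(x)^2\le2n\sum_{i=0}^{2n-1}g(x+ie_1),\qquad g(y)=V_yf(y)^2+(f(y+e_1)-f(y))^2 .
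\]
Since $\min(1,\lambda)\sum_yg(y)\le\langle f,Hf\rangle$, summing over $x$ gives $H_D\ge2E_*$.

The matrix $S=1-(H_D-E)/K$ thus satisfies $0\le S\le1-m_1$, and $S^i(x,y)=0$ for $i<|x-y|$. The series $G_D=K^{-1}\sum_{i\ge0}S^i$ gives
\[
 |G_D(x,y)|\le E_*^{-1}\exp(-m_1|x-y|).
\]
As $E_*^{-1}\le\exp(\sqrt{L_1})$, the cell is $m_1$-good.

\smallskip
\noindent\textbf{Step 2: the induction.}
Assume the bound at the scale $\ell=L_j$. Let $L=L_{j+1}$, and let $\cell$ be an $L$-cell. Call an $\ell$-cell \emph{bad} if it is not $m_j$-good. We exclude two events.

The first is that $\cell^+$ contains at least $3^d\ell$ bad $\ell$-cells. Split the $\ell$-cells into $3^d$ classes according to their position modulo $3\ell$. Cells in one class are bad independently, and on this event some class has $\ell$ bad cells. So its probability is at most
\[
 \bigl((3L)^d\exp(-\ell^{1/\alpha})\bigr)^\ell\le\exp(-2\ell).
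\]

For the second, consider all pairs $(\Lambda,B)$ in which $\Lambda\subset\cell^+$ is a union of $L$-cells and $B\subset\Lambda$ is a union of fewer than $3^d\ell$ $\ell$-cells. Each has $|B|\le\ell^{d+2}$, and there are at most $2^{3^d}((3L)^d+1)^{3^d\ell}\le\exp(\ell^2)$ pairs. We exclude the event of Theorem~\ref{thm:wegner}, with rate $m_{j+1}$, for all of them. This has probability at most $\exp(\ell^2-\ell^3)$.

Suppose that neither event occurs. Let $\Lambda\subset\cell^+$ be a union of $L$-cells, and let $B$ be the union of its bad $\ell$-cells. By Lemma~\ref{lem:patch}, $\Lambda\setminus B$ is $(\ell,m_{j+1})$-regular. Since $(\Lambda,B)$ is one of the pairs above, $\Lambda$ is $(\sqrt L,m_{j+1})$-regular. Thus $\cell$ is $m_{j+1}$-good, except with probability at most $\exp(-2\ell)+\exp(\ell^2-\ell^3)\le\exp(-\ell)$.
\end{proof}

\subsection{From one energy to all energies}
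From now on $E_*$, $m$, and $L_j$ are those of Theorem~\ref{thm:msa}. Put $I=[0,E_*]$ and $c=m/16$.

\begin{lemma}\label{lem:dichotomy}
For every large $j$ there is an event $\Omega_j$, with $\P[\Omega_j]\ge1-\exp(-L_{j-2}/2)$, on which the following holds. For every $E\in I$, every solution $\psi:\Z^d\to\C$ of $H\psi=E\psi$ satisfies at least one of
\begin{align}
 |\psi(0)|&\le\exp(-cL_j)\|\psi\|_{\ell^\infty(Q_{2L_j})},\label{eq:alt-1}\\
 |\psi(x)|&\le\exp(-c|x|)\|\psi\|_{\ell^\infty(Q_{2|x|})}\quad\text{for all $x$ with }8L_j\le|x|\le8L_{j+1}.\label{eq:alt-2}
\end{align}
\end{lemma}

\begin{proof}
Write $\ell=L_{j-1}$, $L=L_j$, and $\Lambda=\{-L,\dots,2L-1\}^d$.

\smallskip
\noindent\textbf{Step 1: a short list of energies.}
Showing the energy in the notation, define
\[
 F(E)=\sum_{y\in\Lambda,\ |y|\ge L}G_\Lambda(0,y;E)^2 .
\]
Let $\Sigma$ be the set of $E\in I$ that are eigenvalues of $H_\Lambda$ or satisfy $F(E)>e^{-mL}$. If the $L$-cell containing the origin is $m$-good at $E$, then $F(E)\le(3L)^de^{2\sqrt L-2mL}$, so $E\notin\Sigma$. By Theorem~\ref{thm:msa} and Fubini's theorem, the Lebesgue measure of $\Sigma$ has mean at most $e^{-\ell}$. By Markov's inequality it is at most $e^{-\ell/2}$, except with probability $e^{-\ell/2}$.

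Let $Z\subset I$ consist of the endpoints of $I$, the eigenvalues of $H_\Lambda$ in $I$, and the solutions of $F(E)=e^{-mL}$ in $I$. The function $F(E)\det(H_\Lambda-E)^2$ is a polynomial of degree less than $2|\Lambda|$, so $Z$ has at most $3|\Lambda|+2$ points. Each component of $I\setminus Z$ lies in $\Sigma$ or is disjoint from it. Hence, with probability at least $1-e^{-\ell/2}$,
\begin{equation}\label{eq:near-Z}
 \dist(E,Z)\le e^{-\ell/2}\le e^{-m\ell}\qquad\text{for all }E\in\Sigma .
\end{equation}

Consider the $\ell$-cells $\cell$ that meet the annulus $\{y:4L\le|y|\le12L_{j+1}\}$. For each of them $\cell^+$ is disjoint from $\Lambda$, while $Z$ depends only on $V|_\Lambda$. Let $\Omega_j$ be the event that \eqref{eq:near-Z} holds and that all these cells are $m$-good at every energy in $Z$. Conditioning on $V|_\Lambda$ and using Theorem~\ref{thm:msa}, we find for large $j$ that
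\[
 1-\P[\Omega_j]\le e^{-\ell/2}+(3|\Lambda|+2)(25L_{j+1})^d\exp(-L_{j-2})\le\exp(-L_{j-2}/2).
\]

\smallskip
\noindent\textbf{Step 2: the two alternatives.}
Assume $\Omega_j$, and let $H\psi=E\psi$ with $E\in I$. If $E\notin\Sigma$, then \eqref{eq:poisson} on $\Lambda$ gives
\[
 |\psi(0)|\le2d|\Lambda|e^{-mL/2}\|\psi\|_{\ell^\infty(Q_{2L})},
\]
which implies \eqref{eq:alt-1}.

If $E\in\Sigma$, choose $E'\in Z$ with $|E-E'|\le e^{-m\ell}$. Let $y$ lie in the annulus, and let $\cell$ be its $\ell$-cell. Apply \eqref{eq:poisson} on $\cell^+$ at the energy $E'$. Since $(H-E')\psi=(E-E')\psi$, we get
\[
 |\psi(y)|\le(2d+1)(3\ell)^de^{\sqrt\ell-m\ell}\|\psi\|_{\ell^\infty(Q_{2\ell}(y))}\le e^{-m\ell/2}\|\psi\|_{\ell^\infty(Q_{2\ell}(y))}.
\]
For $8L\le|x|\le8L_{j+1}$, the cube $Q_{|x|/2}(x)$ lies in the annulus. Starting at $x$, we may therefore iterate this inequality $\lfloor|x|/(4\ell)\rfloor\ge|x|/(8\ell)$ times. This gives \eqref{eq:alt-2}.
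\end{proof}

\subsection{Localization}\label{ssec:loc}
We use the Schnol--Berezanskii theorem in the following form; see \cite[Section 7.1]{Kir08}. For any bounded real potential on $\Z^d$, there is a Borel set $\mathcal N\subset\R$ with $P_H(\mathcal N)=0$ such that, for every real $E\notin\mathcal N$, the equation $H\psi=E\psi$ has a nonzero polynomially bounded solution.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\noindent\textbf{Step 1: spectral localization.}
By the Borel--Cantelli lemma and translation invariance, almost surely each translate of $V$ belongs to $\Omega_j$ for all large $j$. Fix such a $V$, and let $\psi\ne0$ be a polynomially bounded solution with energy in $I$. After a translation we may assume that $\psi(0)\ne0$. Then \eqref{eq:alt-1} fails for all large $j$. So \eqref{eq:alt-2} holds for all large $j$, and $\psi$ decays exponentially.

This applies in particular to every eigenfunction with eigenvalue in $I$. It also shows that every point of $I\setminus\mathcal N$ is an eigenvalue. There are only countably many eigenvalues, so the spectrum in $I$ is pure point.

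\smallskip
\noindent\textbf{Step 2: dynamical localization.}
Define
\[
 \Gamma(x)=\sup_{t\in\R}|\langle\delta_x,\exp(-itH)P_H(I)\delta_0\rangle|\le1 .
\]
By Step 1, the range of $P_H(I)$ almost surely has an orthonormal basis $(\psi_i)$ of eigenfunctions. Let $|x|$ be large, and choose $j$ with $8L_j\le|x|\le8L_{j+1}$. On $\Omega_j$, either alternative in Lemma~\ref{lem:dichotomy} gives $|\psi_i(0)\psi_i(x)|\le e^{-cL_j}\|\psi_i\|^2_{\ell^\infty(Q_{2|x|})}$. By Bessel's inequality, on $\Omega_j$,
\[
 \Gamma(x)\le\sum_i|\psi_i(0)\psi_i(x)|\le e^{-cL_j}\sum_{y\in Q_{2|x|}}\sum_i|\psi_i(y)|^2\le(33L_{j+1})^de^{-cL_j}.
\]
Hence $\E[\Gamma(x)]\le2\exp(-L_{j-2}/2)$. Since $L_{j-2}\ge(|x|/8)^{1/\alpha^3}$, there is $C=C(d,\lambda)$ such that
\begin{equation}\label{eq:correlator}
 \E[\Gamma(x)]\le C\exp\bigl(-|x|^{1/\alpha^4}\bigr)\qquad\text{for all }x\in\Z^d .
\end{equation}

The supremum in \eqref{eq:SDL} is at most the $s$-th power of $\Phi=\sum_x(1+\|x\|_2^2)^{bd/2}\Gamma(x)$. For $s\ge1$, Minkowski's inequality, the bound $\Gamma\le1$, and \eqref{eq:correlator} give
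\[
 \E[\Phi^s]^{1/s}\le\sum_{x\in\Z^d}(1+\|x\|_2^2)^{bd/2}\,\E[\Gamma(x)]^{1/s}<\infty .
\]
The case $0<s<1$ follows from the case $s=1$ by Jensen's inequality.
\end{proof}

\begin{thebibliography}{FMSS85}

\bibitem[AM93]{AM93}
Michael Aizenman and Stanislav Molchanov.
\newblock Localization at large disorder and at extreme energies: an elementary derivation.
\newblock {\em Comm. Math. Phys.}, 157(2):245--278, 1993.

\bibitem[And58]{And58}
Philip W. Anderson.
\newblock Absence of diffusion in certain random lattices.
\newblock {\em Phys. Rev.}, 109(5):1492--1505, 1958.

\bibitem[BGS02]{BGS02}
Jean Bourgain, Michael Goldstein, and Wilhelm Schlag.
\newblock Anderson localization for Schr\"odinger operators on $\Z^2$ with quasi-periodic potential.
\newblock {\em Acta Math.}, 188(1):41--86, 2002.

\bibitem[BK05]{BK05}
Jean Bourgain and Carlos E. Kenig.
\newblock On localization in the continuous Anderson-Bernoulli model in higher dimension.
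\newblock {\em Invent. Math.}, 161(2):389--426, 2005.

\bibitem[Bou04]{Bou04}
Jean Bourgain.
\newblock On localization for lattice Schr\"odinger operators involving Bernoulli variables.
\newblock In {\em Geometric aspects of functional analysis}, Lecture Notes in Math. 1850, pages 77--99. Springer, 2004.

\bibitem[Chu12]{Chu12}
Victor Chulaevsky.
\newblock From fixed-energy MSA to dynamical localization: a continuing quest for elementary proofs.
\newblock {\em arXiv preprint arXiv:1205.5763}, 2012.

\bibitem[CKM87]{CKM87}
Ren\'e Carmona, Abel Klein, and Fabio Martinelli.
\newblock Anderson localization for Bernoulli and other singular potentials.
\newblock {\em Comm. Math. Phys.}, 108(1):41--66, 1987.

\bibitem[CS83]{CS83}
Walter Craig and Barry Simon.
\newblock Log H\"older continuity of the integrated density of states for stochastic Jacobi matrices.
\newblock {\em Comm. Math. Phys.}, 90(2):207--218, 1983.

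\bibitem[DK89]{DK89}
Henrique von Dreifus and Abel Klein.
\newblock A new proof of localization in the Anderson tight binding model.
\newblock {\em Comm. Math. Phys.}, 124(2):285--299, 1989.

\bibitem[DS01]{DS01}
David Damanik and Peter Stollmann.
\newblock Multi-scale analysis implies strong dynamical localization.
\newblock {\em Geom. Funct. Anal.}, 11(1):11--29, 2001.

\bibitem[DS20]{DS20}
Jian Ding and Charles K. Smart.
\newblock Localization near the edge for the Anderson Bernoulli model on the two dimensional lattice.
\newblock {\em Invent. Math.}, 219(2):467--506, 2020.

\bibitem[ETV11]{ETV11}
Alexander Elgart, Martin Tautenhahn, and Ivan Veseli\'c.
\newblock Anderson localization for a class of models with a sign-indefinite single-site potential via fractional moment method.
\newblock {\em Ann. Henri Poincar\'e}, 12(8):1571--1599, 2011.

\bibitem[FMSS85]{FMSS85}
J\"urg Fr\"ohlich, Fabio Martinelli, Elisabetta Scoppola, and Thomas Spencer.
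\newblock Constructive proof of localization in the Anderson tight binding model.
\newblock {\em Comm. Math. Phys.}, 101(1):21--46, 1985.

\bibitem[FS83]{FS83}
J\"urg Fr\"ohlich and Thomas Spencer.
\newblock Absence of diffusion in the Anderson tight binding model for large disorder or low energy.
\newblock {\em Comm. Math. Phys.}, 88(2):151--184, 1983.

\bibitem[GK01]{GK01}
Fran\c{c}ois Germinet and Abel Klein.
\newblock Bootstrap multiscale analysis and localization in random media.
\newblock {\em Comm. Math. Phys.}, 222(2):415--448, 2001.

\bibitem[GK13]{GK13}
Fran\c{c}ois Germinet and Abel Klein.
\newblock A comprehensive proof of localization for continuous Anderson models with singular random potentials.
\newblock {\em J. Eur. Math. Soc.}, 15(1):53--143, 2013.

\bibitem[GN26]{GN26}
Shirshendu Ganguly and Asaf Nachmias.
\newblock Eigenfunctions of Bernoulli Schr\"odinger operators have almost full support.
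\newblock {\em arXiv preprint arXiv:2612.35493}, 2026.

\bibitem[Imb21]{Imb21}
John Z. Imbrie.
\newblock Localization and eigenvalue statistics for the lattice Anderson model with discrete disorder.
\newblock {\em Rev. Math. Phys.}, 33(8):2150024, 2021.

\bibitem[Kir08]{Kir08}
Werner Kirsch.
\newblock An invitation to random Schr\"odinger operators.
\newblock In {\em Random Schr\"odinger operators}, Panor. Synth\`eses 25, pages 1--119. Soc. Math. France, 2008.

\bibitem[LLZ26]{LLZ26}
Linjun Li, Shihe Liu, and Lingfu Zhang.
\newblock Localization near the edge for the lattice Anderson-Bernoulli model in general dimension.
\newblock {\em arXiv preprint arXiv:2609.30209}, 2026.

\bibitem[LSZ26]{LSZ26}
Shihe Liu, Yunfeng Shi, and Zhifei Zhang.
\newblock Anderson localization for the hierarchical Anderson-Bernoulli model on $\Z^d$.
\newblock {\em arXiv preprint arXiv:2604.18989}, 2026.

\bibitem[LZ22]{LZ22}
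Linjun Li and Lingfu Zhang.
\newblock Anderson-Bernoulli localization on the three-dimensional lattice and discrete unique continuation principle.
\newblock {\em Duke Math. J.}, 171(2):327--415, 2022.

\bibitem[MS85]{MS85}
Fabio Martinelli and Elisabetta Scoppola.
\newblock Remark on the absence of absolutely continuous spectrum for $d$-dimensional Schr\"odinger operators with random potential for large disorder or low energy.
\newblock {\em Comm. Math. Phys.}, 97(3):465--471, 1985.

\bibitem[RZ25]{RZ25}
Nishant Rangamani and Xiaowen Zhu.
\newblock Dynamical localization for the singular Anderson model in $\Z^d$.
\newblock {\em J. Math. Phys.}, 66(2):023505, 2025.

\end{thebibliography}
\end{document}
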